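\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}\newcommand{\one}{\mathbf{1}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathcal{K}}\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}\newcommand{\FF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}\newcommand{\Lip}{\mathrm{Lip}}
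\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Gr}{Gr}

\title[Rational planes and quadratic uniformity of CM points]
{Rational planes in four-space and quadratic uniformity of CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E16, 11H55, 11F72, 11B30}
\keywords{Gauss composition, Klein vectors, CM points, Gowers norms}

\begin{document}
\begin{abstract}
We prove that the rational planes of discriminant $D$ in Euclidean four-space equidistribute jointly with their shapes and the shapes of their orthogonal complements, with error term $O(D^{-\delta})$ and with no splitting condition on $D$.
The same holds for the four CM points attached to a plane.
Both results rest on a power-saving bound for the Gowers $U^3$-norm of an automorphic function on an imaginary quadratic class group.
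We derive this bound from the description of Gauss composition by planes of integral matrices.
\end{abstract}
\maketitle

\section{Introduction}
Aka, Feller, Miller, and Wieser \cite{AFMW} describe Gauss composition through planes in $\Mat_2(\Z)$ and apply this to Seifert surfaces.
Here we use their description to obtain a polynomial rate in an equidistribution problem for rational planes.
The results on planes are stated in \S\ref{ss:planes}.
They follow from a theorem on class groups, stated in \S\ref{ss:unif}, whose proof occupies \S\S\ref{s:prelim}--\ref{s:unif} and makes no reference to Euclidean four-space.

\subsection{Planes of a fixed discriminant}\label{ss:planes}
A \emph{plane} is an oriented primitive sublattice $L\subset\Z^4$ of rank two, and its \emph{discriminant} is the square of its covolume.
The set $\RR_D$ of planes of discriminant $D$ is non-empty exactly when $D\not\equiv0,7,12,15\pmod{16}$ \cite[\S2]{AEW}. We call such $D$ \emph{admissible}.
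Let $X=\SL_2(\Z)\backslash\HH$, and let $\XX$ be its quotient by $z\mapsto-\bar z$, the space of similarity classes of rank two lattices.
A plane gives a point of the Grassmannian $\Gr_{2,4}(\R)$ and two \emph{shapes} $[L],[L^\perp]\in\XX$, where $L^\perp$ is the orthogonal complement in $\Z^4$.
Integrals over these spaces refer to the natural probability measures.
We write $\E$ for averages, and $\|f\|_\Lip$ for the supremum of $|f|$ plus the Lipschitz constant of $f$.

When all discriminants up to $D$ are taken together, the distribution of these data is known with a polynomial rate, by work of Maass \cite{Ma}, Schmidt \cite{Sch}, and Horesh and Karasik \cite{HK}; see also \cite{Di}.
For a single discriminant, equidistribution of $(L,[L],[L^\perp])$ is part of a conjecture of Aka, Einsiedler, and Wieser \cite[\S1]{AEW}, and is a case of \cite[Conj.~1.1]{AMW}.
It is proved in \cite{AEW} when $-D$ is a non-zero square modulo two fixed odd primes.
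That proof uses the classification of joinings and, as its authors point out, gives no error term.
An effective version with Luethi and Michel is announced in \cite{AEW}, but the later account in \cite[Rem.~1.7]{AMW} excludes two-dimensional subspaces from that work.
We obtain a polynomial rate for all admissible $D$.

\begin{theorem}\label{thm:triple}
There is $\delta>0$ such that, for all admissible $D$ and all bounded Lipschitz functions $\Phi$ on $\Gr_{2,4}(\R)\times\XX\times\XX$,
\[
\E_{L\in\RR_D}\Phi\big(L,[L],[L^\perp]\big)=\int\Phi+O\big(\|\Phi\|_\Lip D^{-\delta}\big).
\]
\end{theorem}

Identify $\R^4$ with the Hamilton quaternions and $\R^3$ with the pure ones.
If $(v_1,v_2)$ is an oriented basis of $L\in\RR_D$, the pure parts of $v_1\bar v_2$ and $\bar v_2v_1$ are the \emph{Klein vectors} $a_1(L),a_2(L)\in\Z^3$ of \cite{AEW}.
They have length $\sqrt D$ and determine $L$.
We show that the two shapes are nearly independent of any product of functions of the two Klein vectors, with no regularity assumed of these functions.

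\begin{theorem}\label{thm:indep}
There is $\delta>0$ such that, for all admissible $D$, all functions $g_1,g_2\colon\Z^3\to[-1,1]$, and all $f_1,f_2\colon\XX\to\R$ with $\|f_i\|_\Lip\le1$,
\[
\E_{L\in\RR_D}\,g_1(a_1(L))\,g_2(a_2(L))\Big(f_1([L])f_2([L^\perp])-\int f_1\int f_2\Big)\ll D^{-\delta}.
\]
\end{theorem}

Write $[a^\perp]$ for the shape of $a^\perp\cap\Z^3$.
The four CM points attached to a plane in \cite{AEW} are $[L]$, $[L^\perp]$, $[a_1(L)^\perp]$, and $[a_2(L)^\perp]$.

\begin{cor}\label{cor:four}
There is $\delta>0$ such that, for all admissible $D$ and all bounded Lipschitz functions $\Phi$ on $\XX^4$,
\[
\E_{L\in\RR_D}\Phi\big([L],[L^\perp],[a_1(L)^\perp],[a_2(L)^\perp]\big)=\int\Phi+O\big(\|\Phi\|_\Lip D^{-\delta}\big).
\]
\end{cor}

\begin{example}
Let $S_1,S_2\subset\Z^3$ be any sets such that a proportion at least $D^{-\delta/2}$ of the planes in $\RR_D$ have $(a_1,a_2)\in S_1\times S_2$.
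By Theorem~\ref{thm:indep}, the pairs $([L],[L^\perp])$ coming from these planes alone equidistribute, with error $O(D^{-\delta/2})$.
\end{example}

The full conjecture of \cite{AEW} concerns $L$ together with all four CM points.
It contains the problem of Aka, Einsiedler, and Shapira \cite{AES} on the pairs $(a/|a|,[a^\perp])$, about which we prove nothing new.
Our implied constants are absolute, but they are ineffective because we use Siegel's theorem.

\subsection{Quadratic uniformity of CM points}\label{ss:unif}
Let $G$ be the class group, written additively, of the order of discriminant $\Delta<0$.
We do not assume that $\Delta$ is fundamental.
A class $s$ has a CM point $z_s\in X$, so a function $f$ on $X$ gives a function $f(s)=f(z_s)$ on $G$.
For real $f$, the Gowers norm \cite{Go} is defined by
\[
\|f\|_{U^3}^8=\E_{c,d\in G}\big(\E_{s\in G}f(s)f(s+c)f(s+d)f(s+c+d)\big)^2.
\]

\begin{theorem}\label{thm:U3}
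There is $\delta>0$ such that $\|f-\int f\|_{U^3}\ll\|f\|_\Lip|\Delta|^{-\delta}$ for all negative discriminants $\Delta$ and all bounded Lipschitz functions $f\colon X\to\R$.
\end{theorem}

The corresponding statement for the $U^2$-norm says that $f-\int f$ correlates with no character of $G$.
This is the twisted form of Duke's theorem \cite{Du,HM}, and it is a consequence of subconvexity.
Theorem~\ref{thm:U3} also excludes correlation with quadratic phases, to which no $L$-function is attached.

\begin{remark}
Earlier work on joint problems of this kind relies on split primes.
Besides \cite{AES,AEW}, we mention Blomer, Brumley, and Radziwi\l\l\ \cite{BBR}, who treat the pairs $(a/|a|,[a^\perp])$ for square-free $|a|^2$ when the associated Dirichlet $L$-function has no zeros close to $1$.
The zero-free half-plane announced in \cite{Op} supplies that hypothesis, but the resulting saving is at best a power of $\log\log D$.
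Our argument uses neither split primes nor \cite{Op}.
For planes in other quadratic spaces, see \cite{AAW}.
\end{remark}

\subsection{The role of Gauss composition}
By \cite[Thm.~4.1, Cor.~4.2]{AFMW}, a plane in $\Mat_2(\Z)$ whose Klein vectors have classes $s$ and $t$ carries, up to signs, a form of class $s-t$, and its complement carries one of class $s+t$.
A version of these relations appears in \cite[\S8]{AEW}.
Theorem~\ref{thm:indep} is thus about the pattern $(s,t,s-t,s+t)$.
Characters do not control this pattern, because every quadratic form satisfies $Q(s+t)+Q(s-t)=2Q(s)+2Q(t)$.
This is why Theorem~\ref{thm:U3} is needed.
Its proof uses the composition law twice more.

\begin{proof}[Outline of the proof of Theorem~\ref{thm:U3}]
A Hecke kernel $\KK(s,t)$ counts integral matrices of determinant $m$.
Put $(s,t)=(a+b,a-b)$ and split each matrix along the plane above and its complement.
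Then $\KK$ counts solutions of $\Nr\xi-\Nr\eta=m|\Delta|$, where $\eta$ lies in a lattice depending only on $a$, and $\xi$ in one depending only on $b$.
We test $\KK$ against a weight that is an average of product functions both in $(s,t)$ and in $(a,b)$.

In the coordinates $(s,t)$, a large sieve lets us insert the condition $\ell\mid\eta$ on average over primes $\ell$, whether or not they split.
In the coordinates $(a,b)$, we then apply Cauchy--Schwarz in $\eta/\ell$.
The composition law turns the off-diagonal terms into another Hecke kernel, now tested against a weight that characters do control.
Finally, we isolate single automorphic forms by varying the kernel.
\end{proof}

The use of auxiliary primes before Cauchy--Schwarz is modelled on Linnik's dispersion method \cite{Li} and on amplification as in \cite{DFI}.
The manipulations of Gowers norms are standard \cite{Go,GT}.

\subsection*{Organization of the paper}
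In \S\ref{s:prelim}, we record a uniform version of Duke's theorem and deduce a large sieve inequality.
In \S\ref{s:comp}, we put the composition law into the form we need.
In \S\ref{s:unif}, we prove Theorem~\ref{thm:U3}.
In \S\ref{s:planes}, we deduce the results of \S\ref{ss:planes}.
In \S\ref{s:open}, we list some remaining questions.

\section{Preliminaries}\label{s:prelim}
The letters $A$ and $\delta$ denote a large and a small positive absolute constant, and may change from line to line.
Implied constants depend at most on an arbitrarily small $\eps>0$.
We often use that a bound $D^\eps Y^{-c}+Y^AD^{-\delta}$, valid for all $Y\ge1$ and a fixed $c>0$, gives $O(D^{-\delta})$ with a new $\delta$.

\subsection{CM points}
In \S\S\ref{s:prelim}--\ref{s:unif}, $\OO\subset K\subset\C$ is the quadratic order of discriminant $\Delta<0$, $D=|\Delta|$, and $G=\Pic(\OO)$.
We may assume that $D$ is large.
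The variables $a,b,c,d,e,s,t$ in averages range over $G$.
Siegel's theorem and genus theory give
\[
|G|\gg D^{1/2-\eps},\qquad |G[2]|=[G:2G]\ll D^\eps.
\]
Counting square roots of $\Delta$ shows that $\OO$ has $O(n^\eps\gcd(n,D)^{1/2})$ ideals of norm $n$.
Also, $\sum_{1\le n\le N}\gcd(n,D)\ll ND^\eps$.

For $z\in\HH$ with imaginary part $y$, let $\Lambda_z\subset\C$ be the lattice with basis $(z/\sqrt y,1/\sqrt y)$.
We take $z_s$ in the standard fundamental domain $\FF$, so that $\Lambda_{z_s}$ is a complex multiple of each ideal in the class $s$, and we put $y_s=\operatorname{Im}z_s$.
The least norm of an integral ideal in $s$ is $\sqrt D/(2y_s)$. Hence
\begin{equation}\label{eq:height}
\E_s\one[y_s\ge Y]\ll D^\eps Y^{-1},\qquad \E_s\,y_s\ll D^\eps.
\end{equation}
Let $M_s\in\Mat_2(\Z)$ be the matrix of multiplication by $\sqrt\Delta$ on $\Lambda_{z_s}$.
It has trace $0$ and determinant $-\Delta$.

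\subsection{Duke's theorem with twist and level}
For square-free $q$ coprime to $2\Delta$, let $V_q$ be the set of matrices modulo $q$ of trace $0$ and determinant $-\Delta$.
We have $V_q=\prod_{\ell\mid q}V_\ell$ and $|V_\ell|=\ell^2\pm\ell$, and $\SL_2(\Z)$ acts transitively on $V_q$ by conjugation.
Letting it act on pairs by change of basis, we obtain a connected congruence cover $X_q=\SL_2(\Z)\backslash(\HH\times V_q)$ of $X$.
Let $\Omega\ge0$ be the Laplacian.

\begin{prop}\label{prop:duke}
There are absolute constants $\delta_0,N>0$ such that, for all characters $\chi$ of $G$ and all $\varphi\in C_c^\infty(X_q)$,
\[
\E_s\chi(s)\varphi(z_s,M_s)=\one[\chi=1]\int\varphi+O\big(q^AD^{-\delta_0}\|(1+\Omega)^N\varphi\|_2\big).
\]
\end{prop}

This is well known in substance; see \cite{CU,HM} and \cite[\S4]{ELMV}.
We recall the derivation in order to check the uniformity.
Its main input is the subconvexity theorem of Michel and Venkatesh \cite[Thms.~1.1, 1.2]{MV}: for unitary generic automorphic representations $\pi_1,\pi_2$ of $\GL_2(\A)$, and with $C$ the analytic conductor,
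\begin{equation}\label{eq:subconvex}
L(\tfrac12,\pi_1)\ll C(\pi_1)^{1/4-\delta},\qquad
L(\tfrac12,\pi_1\otimes\pi_2)\ll C(\pi_2)^AC(\pi_1)^{1/2-\delta}.
\end{equation}

\begin{proof}
Identify $\OO$ with $\Z^2$, so that $\mathbf T=K^\times/\Q^\times$ is a torus in $\PGL_2$.
The surface $X_q$ is the adelic quotient for the centralizer of $\sqrt\Delta$ modulo $q$ in $\GL_2(\widehat\Z)$.
The left-hand side is the period $\Pi(\varphi)$ of $\varphi(tg_\infty)\chi(t)$ for the probability measure on $\mathbf T(\Q)\backslash\mathbf T(\A)$, where $g_\infty$ moves $i$ to the fixed point of $\mathbf T(\R)$.
By the spectral expansion and the upper bound in Weyl's law, it suffices to prove $\Pi(\varphi)\ll(qT)^AD^{-\delta}$ when $\varphi$ is a normalized cusp form in an irreducible representation $\pi$, or a normalized unitary Eisenstein series.
Here $T=1+|r|$, where $r$ is the spectral parameter.

Write $\Delta=\Delta_K\mathsf f^2$ with $\Delta_K$ fundamental, and let $\mathsf c\mid\mathsf f$ be the conductor of $\chi$.
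The theta series $\theta_\chi$ has conductor $|\Delta_K|\mathsf c^2$.
Fix a prime $p$, with $p^n\,\|\,\mathsf f$ and $p^c\,\|\,\mathsf c$.
Put $U_j=(\Z_p+p^j\OO_{K,p})^\times/\Z_p^\times$ and give $U_0$ volume $1$. Then $U_j$ has volume $O(p^{-j})$.
For $t\in\mathbf T(\Q_p)$, let $d(t)$ be the valuation of the norm of a primitive representative of $t$ in $\OO_p$.
This is the distance by which $t$ moves the base vertex of the Bruhat--Tits tree.
It equals $0$ on $U_n$ and $2(n-j)$ on $U_j\setminus U_{j+1}$ for $j<n$.
On each non-trivial coset of $U_0$ it has a constant value $2n+i$, and each $i\ge1$ occurs at most twice.
A function of $d(t)$ is therefore a combination of the indicator functions of the $U_j$ and of these cosets.
Since $\chi$ integrates to zero over cosets of $U_j$ for $j<c$, we get
\begin{equation}\label{eq:local}
\int_{\mathbf T(\Q_p)}\Xi(d(t))\chi(t)\,dt\ll(n+1)^2p^{-c-\kappa(n-c)}
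\end{equation}
whenever $|\Xi(d)|\le(d+1)p^{-\kappa d/2}$ and $\frac12\le\kappa\le1$.

In the cuspidal case, we use Waldspurger's formula \cite{Wa}, \cite[Thm.~1.4]{YZZ}.
Together with Siegel's theorem and the lower bound \cite{HL} for $L(1,\pi,\mathrm{Ad})$, it gives
\[
|\Pi(\varphi)|^2\ll(qT)^AD^\eps\,\frac{|L(\frac12,\theta_\chi\otimes\pi)|}{|\Delta_K|^{1/2}}\,
\Big|\int_{\prod_{p\mid q\Delta}\mathbf T(\Q_p)}\langle\pi(t)\varphi,\varphi\rangle\chi(t)\,dt\Big|.
\]
The integral is a tensor product of local Hermitian forms, evaluated at $\varphi$.
We bound matrix coefficients using the known exponent $\frac14$ towards the Ramanujan conjecture.
The places $p\mid q$ then contribute $O(q^A)$.
At $p\mid\Delta$ the vector is spherical, and \eqref{eq:local} applies with $\kappa=\frac12$.
By \eqref{eq:subconvex},
\[
|\Pi(\varphi)|^2\ll(qT)^AD^\eps(|\Delta_K|\mathsf c^2)^{-\delta}(\mathsf f/\mathsf c)^{-1/2},
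\]
which suffices.

Now let $\varphi$ be the Eisenstein series of a section induced from a Dirichlet character $\mu$ modulo $q$.
As $\mathbf T(\Q)$ acts simply transitively on $\mathbb P^1(\Q)$, the period unfolds, by analytic continuation, to the integral of the section against $\chi$ over $\mathbf T(\A)$, divided by a volume $\gg|\Delta_K|^{1/2-\eps}$.
The real place contributes $O(D^{1/4})$, and the places $p\mid q$ contribute $O(q^A)$.
At $p\nmid q$ the section is a function of $d(t)$ of modulus $p^{-d(t)/2}$.
So the places $p\mid\Delta$ contribute $O(D^\eps\mathsf f^{-1})$, by \eqref{eq:local} with $\kappa=1$.
The remaining places give the Euler factors of $L(\frac12+ir,\theta_\chi\otimes\mu)/L(1+2ir,\mu^2)$.
Thus $\Pi(\varphi)\ll(qT)^AD^{-1/4+\eps}|L(\frac12+ir,\theta_\chi\otimes\mu)|$, and \eqref{eq:subconvex} applies again.
\end{proof}

\subsection{A large sieve and the cut norm}
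For $P\ge2$, let $\PP$ be the set of primes in $[P,2P]$ that do not divide $2\Delta$.
For $w\colon G\to\C$ and $\ell\in\PP$, define a function of mean zero on $V_\ell$ by
\[
w_\ell(M)=|V_\ell|\,\E_sw(s)\one[M_s\equiv M\bmod\ell]-\E_sw(s).
\]

\begin{lem}\label{lem:sieve}
There is an absolute $\delta_1>0$ such that the following hold for $P\le D^{\delta_1}$.
\begin{enumerate}
\item[(a)] For $q\in\PP\cup\{1\}$, $M\in V_q$, and $Y>0$,
\[
\E_s\one[y_s\ge Y,\ M_s\equiv M\bmod q]\ll|V_q|^{-1}Y^{-3/4}.
\]
\item[(b)] If $|w|\le1$ and $w(s)=0$ for $y_s>P$, then $\sum_{\ell\in\PP}\E_{M\in V_\ell}|w_\ell(M)|^2\ll1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\frac12\le Y\le Y'$ with $Y'\ge2$, choose $\Psi\in C_c^\infty(\HH)$ majorizing the indicator function of $\{z\in\FF:Y\le\operatorname{Im}z\le Y'\}$, with integral $O(1/Y)$ and derivatives polynomially bounded in $Y'$.
For $g\colon V_q\to\C$, Proposition~\ref{prop:duke} gives
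\begin{equation}\label{eq:majorant}
\E_s\sum_{\gamma\in\SL_2(\Z)}(\Psi\otimes g)\big(\gamma(z_s,M_s)\big)=c_\Psi\,\E_{V_q}g+O\big((qY')^AD^{-\delta_0}\|g\|_\infty\big),
\end{equation}
where $0\le c_\Psi\ll1/Y$ does not depend on $q$.

In (a) we may assume $Y\ge\frac12$. Put $Y'=D^{12\delta_1}$.
By \eqref{eq:height}, the classes with $y_s\ge\max(Y,Y')$ contribute $O(D^{\eps-3\delta_1}Y^{-3/4})$.
By \eqref{eq:majorant}, those with $Y\le y_s\le Y'$ contribute $O(|V_q|^{-1}Y^{-1})$ if $\delta_1$ is small.

Let $\Sigma$ be the sum in (b), and put $W(M)=\sum_\ell w_\ell(M\bmod\ell)$.
Since each $w_\ell$ has mean zero, $\Sigma=\E_sw(s)\overline{W(M_s)}$.
Hence $\Sigma^2\le\E_s\one[y_s\le P]\,|W(M_s)|^2$.
Majorize using $\Psi$ with $(Y,Y')=(\frac12,P)$, expand the square, and apply \eqref{eq:majorant} to each $g=w_\ell\overline{w_{\ell'}}$.
The main terms with $\ell\ne\ell'$ vanish, so $\Sigma^2\ll\Sigma+P^AD^{-\delta_0}$.
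This proves (b) for small $\delta_1$.
\end{proof}

From now on, $P\le D^{\delta_1}$.
The \emph{cut norm} of $H\colon G\times G\to\C$ is
\[
\|H\|_\square=\sup_{|w|,|w'|\le1}|\E_{s,t}H(s,t)w(s)w'(t)|\le\E|H|.
\]

\begin{lem}\label{lem:sep}
Let $Y\ge1$, and let $H$ be supported on $y_s,y_t\le Y$ with $\E|H|\le1$.
Let $W$ be a function on $\{z\in\FF:\operatorname{Im}z\le Y\}^2$ with $\|W\|_\Lip\le1$ for the Euclidean metric.
Then $\|H(s,t)W(z_s,z_t)\|_\square\ll Y^2\|H\|_\square^{1/5}$.
\end{lem}

\begin{proof}
Cut the truncated domain into $O(Y\nu^{-2})$ cells of diameter $\nu$, and replace $W$ by a constant on each product of two cells.
This gives the bound $O(\nu+Y^2\nu^{-4}\|H\|_\square)$.
Take $\nu=\|H\|_\square^{1/5}$.
\end{proof}

\section{Gauss composition and Hecke kernels}\label{s:comp}
Given $z,z'\in\HH$, we view $x\in\Mat_2(\Z)$ as an $\R$-linear map $\C\to\C$ that sends $\Lambda_z$ into $\Lambda_{z'}$, and we write it as $v\mapsto\alpha v+\beta\bar v$.
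Then $\det x=|\alpha|^2-|\beta|^2$, and the operator norm is $\|x\|=|\alpha|+|\beta|$.

\subsection{Gluing a plane to its complement}
Each class $a\in G$ contains an integral ideal $\fa$ of norm coprime to $\Delta$. Fix one, and put $\fn_a=\fa\bar\fa^{-1}$.
This lattice has norm $1$ and class $2a$.
It lies in the ring $\OO'$ obtained from $\OO$ by inverting the integers coprime to $\Delta$.
For $\xi,\eta\in\OO'$, we write $\xi\equiv\eta$ if they agree in the finite ring $\OO'/\sqrt\Delta\,\OO'$.

\begin{lem}\label{lem:comp}
Let $s=a+b$, $t=a-b$, and $(z,z')=(z_s,z_t)$.
There is a bijection between $\Mat_2(\Z)$ and $\{(\xi,\eta)\in\fn_b\times\fn_a:\xi\equiv\eta\}$ under which $|\alpha|^2=\Nr\xi/D$ and $|\beta|^2=\Nr\eta/D$.
Moreover, for every prime $\ell\nmid2\Delta$,
\[
xM_s\equiv M_tx\bmod\ell\iff\eta\in\ell\fn_a,\qquad
xM_s\equiv-M_tx\bmod\ell\iff\xi\in\ell\fn_b.
\]
\end{lem}

The sublattice $\{\eta=0\}=\{x:M_tx=xM_s\}$ is the plane of \cite{AFMW} with Klein vectors $M_t$ and $M_s$, and $\{\xi=0\}$ is its orthogonal complement.
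Their classes $2b=s-t$ and $2a=s+t$ are those given by the composition law.
What matters here is that the rule for gluing them does not depend on $a$ and $b$.
Parametrizations of this kind also occur in \cite[Ch.~II]{GZ}.

\begin{proof}
The lattices $\fa\fb$ and $\fa\bar\fb$ represent $s$ and $t$ and have the same covolume.
We may therefore identify $\Mat_2(\Z)$ with the $\R$-linear maps sending $\fa\fb$ into $\fa\bar\fb$, without changing $|\alpha|$ and $|\beta|$.
Write such a map as
\[
x(v)=(\bar\xi v-\eta\bar v)/\sqrt\Delta,\qquad\xi,\eta\in K.
\]
Localize at a prime $p$, and choose local generators $a_0,b_0$ of $\fa,\fb$, with $a_0=b_0=1$ if $p\mid\Delta$.
Put $\xi_0=\xi\bar b_0/b_0$ and $\eta_0=\eta\bar a_0/a_0$.
The local condition on $x$ is that $v\mapsto(\bar\xi_0v-\eta_0\bar v)/\sqrt\Delta$ preserves $\OO_{(p)}$.
This map sends $1$ to $v_0=(\bar\xi_0-\eta_0)/\sqrt\Delta$, and it sends $\vartheta=(\Delta+\sqrt\Delta)/2$ to $v_0\vartheta+\eta_0$.
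So the condition is that $\xi_0,\eta_0\in\OO_{(p)}$ and $\bar\xi_0-\eta_0\in\sqrt\Delta\,\OO_{(p)}$.
Conjugation is trivial modulo $\sqrt\Delta$, and the congruence is vacuous for $p\nmid\Delta$.
This gives the bijection.

The matrices $xM_s-M_tx$ and $xM_s+M_tx$ are the maps $v\mapsto2\eta\bar v$ and $v\mapsto2\bar\xi v$.
These send $\fa\fb$ into $\ell\fa\bar\fb$ exactly when $\eta\in\ell\fn_a$ and $\xi\in\ell\fn_b$, respectively.
\end{proof}

For $n\ge1$, let $\mathsf r(n)$ be the number of pairs $(a,\eta)$ with $a\in G$, $\eta\in\fn_a$, and $\Nr\eta=n$.
The map $(a,\eta)\mapsto\eta\fn_a^{-1}$ produces an integral ideal of norm $n$, and its fibres have at most $6|G[2]|$ elements. Hence
\begin{equation}\label{eq:r}
\mathsf r(n)\ll(nD)^\eps\gcd(n,D)^{1/2}.
\end{equation}

\subsection{Matrices of bounded norm}
\begin{lem}\label{lem:matrices}
Let $B\ge1$ and $Y\ge\frac12$.
\begin{enumerate}
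\item[(a)] There is a set of $O(B^6Y)$ matrices, with entries $O(B^2Y)$, that contains every non-singular $x\in\Mat_2(\Z)$ having $\|x\|\le B$ for some $z,z'\in\FF$ of imaginary parts at most $Y$.
\item[(b)] For $q\in\PP\cup\{1\}$, let $n_q(s,t)$ count the non-singular $x$ that are invertible modulo $q$, have $\|x\|\le B$ at $(z_s,z_t)$, and satisfy $xM_s\equiv M_tx\bmod q$. Then
\[
|V_q|\,\E_{s,t}\,n_q(s,t)\one[\max(y_s,y_t)\ge Y]\ll B^9Y^{-1/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $y,y'$ be the imaginary parts of $z,z'\in\FF$.
A shortest vector of $\Lambda_z$ has length $y^{-1/2}$.
Both $x$ and its adjugate are injective and have norm at most $B$, so $B^{-2}\le y/y'\le B^2$.
The vector of $\Lambda_z$ with coordinates $(i,j)$ has length $\asymp|i|y^{1/2}+|j|y^{-1/2}$.
The four entries of $x$ are therefore $O(B^2)$, $O(BY)$, $O(B)$, and $O(B^2)$, which proves (a).

For (b), consider the range $Y'\le\max(y_s,y_t)<2Y'$.
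There are $O(B^6Y')$ possible $x$, and both $y_s$ and $y_t$ are at least $Y'/B^2$.
Given $x$, the residue of $M_s$ determines that of $M_t$.
By Lemma~\ref{lem:sieve}(a), each $x$ contributes $O((Y'/B^2)^{-3/2})$.
Now sum over $Y'=2^jY$.
\end{proof}

For $x$ in the set from (a), $|\alpha|^2$ and $|\beta|^2$ have Lipschitz norm $O((BY)^A)$ as functions of $(z,z')$ in the truncated domain.

\subsection{Hecke kernels}
Let $m\ge1$ be an integer and $k$ a function on $[0,\infty)$.
For $q\in\PP\cup\{1\}$, put
\[
\KK_q(s,t)=|V_q|\sum_{\det x=m}\one[xM_s\equiv M_tx\bmod q]\;k(|\beta|^2/m),
\]
with $\beta$ computed at $(z_s,z_t)$. We write $\KK=\KK_1$.
By Lemma~\ref{lem:comp},
\begin{equation}\label{eq:kernel}
\KK_q(a+b,a-b)=|V_q|\sum_{\substack{\xi\in\fn_b,\ \eta\in\fn_a,\ \xi\equiv q\eta\\ \Nr\xi=mD+q^2\Nr\eta}}k\Big(\frac{q^2\Nr\eta}{mD}\Big).
\end{equation}
We say that $(m,k)$ has \emph{complexity} $Z$ if $m\le Z$ and $k$ is real, is supported in $[0,Z]$, and has $\|k\|_\Lip\le1$.
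In that case only matrices with $\|x\|\le3Z$ contribute.

\begin{prop}\label{prop:insert}
If $(m,k)$ has complexity $Z<P$ and $|\PP|\ge P^{1/2}$, then
\[
\|\KK-\E_{\ell\in\PP}\KK_\ell\|_\square\ll Z^AP^{-\delta}.
\]
\end{prop}

\begin{proof}
Let $1\le Y\le P$.
By Lemma~\ref{lem:matrices}(b), the pairs with $\max(y_s,y_t)>Y$ contribute $O(Z^9Y^{-1/2})$.
For the other pairs only $O(Z^6Y)$ matrices $x$ occur, and they are invertible modulo every $\ell\in\PP$.
For each of them, put
\[
H_x(s,t)=\one[y_s,y_t\le Y]\ \E_{\ell\in\PP}\big(|V_\ell|\one[xM_s\equiv M_tx\bmod\ell]-1\big).
\]
Lemma~\ref{lem:sieve}(a) gives $\E|H_x|\ll1$.
If $w,w'$ are supported on classes with $y_s\le Y$, then
\[
\E_{s,t}H_x(s,t)w(s)w'(t)=\E_{\ell\in\PP}\E_{M\in V_\ell}\,w_\ell(M)\,w'_\ell(xMx^{-1}).
\]
So $\|H_x\|_\square\ll1/|\PP|$, by Cauchy--Schwarz and Lemma~\ref{lem:sieve}(b).
We insert the weight $k(|\beta|^2/m)$ using Lemma~\ref{lem:sep} and sum over $x$.
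The total is $O(Z^A(Y^{-1/2}+Y^AP^{-1/10}))$.
Take $Y$ to be a small power of $P$.
\end{proof}

\section{Quadratic uniformity via Hecke kernels}\label{s:unif}
For real $f$ on $G$, define $\|f\|_*\ge0$ by
\[
\|f\|_*^8=\E_{c,d}\big(\E_sf(s)f(s+c)f(s+2d)f(s+c+2d)\big)^2.
\]
Throughout this section $\psi$ runs over the $O(D^\eps)$ characters of $G$ with $\psi^2=1$.
For real functions $p,p'$ on $G$,
\begin{equation}\label{eq:psd}
\langle p,p'\rangle:=\E_{s,d}\,p(s)p'(s+2d)=\sum_\psi\E(p\psi)\,\E(p'\psi).
\end{equation}
This form is symmetric and positive semidefinite, and $\langle p,p\rangle\ge(\E p)^2$.
With $p(s)=f(s)f(s+c)f(s+e)f(s+c+e)$, we have $\|f\|_*^8=\E_{c,e}\langle p,p\rangle\ge\|f\|_{U^3}^8$.
Theorem~\ref{thm:U3} therefore follows from the next statement.

\begin{theorem}\label{thm:star}
For bounded Lipschitz $f\colon X\to\R$, we have $\|f-\int f\|_*\ll\|f\|_\Lip D^{-\delta}$.
\end{theorem}

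\subsection{A weight with two product structures}
Fix a function $F\colon G\to[-1,1]$ such that
\begin{equation}\label{eq:F}
|\E_sF(s)\chi(s)|\le D^{-\delta_0}\quad\text{for all characters }\chi.
\end{equation}
For $u\colon G\to\R$, write $u[a,b]=u(a+b)u(a-b)$. Define
\begin{align*}
R_u(a,b)&=\E_{c,d}\,u[a,b+2d]\,F[a+c,b]\,F[a+c,b+2d],\\
\rho_u(H)&=\E_{a,b}\,H(a+b,a-b)\,R_u(a,b).
\end{align*}
Also put $\omega_{\psi,a'}(b)=\psi(b)F[a',b]$.

\begin{lem}\label{lem:weight}
Let $|u|\le1$.
\begin{enumerate}
\item[(a)] We have $\rho_u(H)\ll D^\eps\|H\|_\square$.
\item[(b)] We have $R_u(a,b)=\sum_\psi\E_{a'}\,\kappa_{\psi,a'}(a)\,\omega_{\psi,a'}(b)$ with $|\kappa_{\psi,a'}|\le1$.
\item[(c)] Define $H_\psi\colon G\times G\to\R$ by requiring, for all functions $J$,
\[
\E_{s,t}H_\psi(s,t)J(s,t)=\E_{a',b,b'}\,\omega_{\psi,a'}(b)\,\omega_{\psi,a'}(b')\,J(b'+b,b'-b).
\]
Then $H_\psi\ll D^\eps$ pointwise, and $\|H_\psi\|_\square\ll D^{\eps-\delta_0}$.
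\end{enumerate}
\end{lem}

\begin{proof}
The distribution of $(s,t)=(a+b,a-b)$ on $G\times G$ has density $\sum_\psi\psi(s)\psi(t)$.
For fixed $c,d$, the expression averaged in $R_u$ is a function of $s$ times a function of $t$, each bounded by $1$.
This proves (a).
For (b), put $a'=a+c$ and $b'=b+2d$, detect the condition $b'-b\in2G$ by the characters $\psi$, and take $\kappa_{\psi,a'}(a)=\E_{b'}\psi(b')u[a,b']F[a',b']$.

The density above also gives $|H_\psi|\le|G[2]|$.
For the cut norm we may absorb $\psi(b'+b)$ into a test function, and must bound
\[
\E_{a',b,b'}F(a'+b)F(a'-b)F(a'+b')F(a'-b')\,w(b'+b)\,w'(b'-b).
\]
Replace $(a',b,b')$ by $(a'+c+d,\,b+c+d,\,b'+c-d)$ and average over $c,d$ first.
The inner average has the form $\E_{c,d}F(s+2c+2d)g(c)g'(d)$ with $|g|,|g'|\le1$.
Expand $F$ in characters. By \eqref{eq:F} and Parseval, the modulus of this average is at most
\[
D^{-\delta_0}\sum_\chi|\E(g\chi^2)|\,|\E(g'\chi^2)|\le D^{-\delta_0}|G[2]|.\qedhere
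\]
\end{proof}

\subsection{Dispersion}
\begin{prop}\label{prop:disp}
If $|u|\le1$ and $(m,k)$ has complexity $Z$, then $\rho_u(\KK)\ll Z^AD^{-\delta}$.
\end{prop}

\begin{proof}
\emph{Step 1: reductions.}
For $0<\nu\le1$, consider the function $k(0)\max(0,1-v/\nu)$ of $v\ge0$.
By \eqref{eq:kernel} and \eqref{eq:r}, its contribution to $\rho_u(\KK)$ has modulus at most
\[
|G|^{-2}\Big(|G|\,\mathsf r(m)+\sum_{1\le n\le\nu mD}\mathsf r(n)\,\mathsf r(mD+n)\Big)\ll Z^AD^\eps(D^{-1/2}+\nu).
\]
The first term comes from $\eta=0$, where $\xi/\sqrt\Delta$ is an element of $\fn_b$ of norm $m$.
The rest of $k$ has Lipschitz norm $O(1/\nu)$ and vanishes at $0$.
It therefore suffices to treat the case $k(0)=0$.
We then extend $k$ by zero to a Lipschitz function on $\R$.

Let $P=D^{\delta_2}$, where $0<\delta_2\le\delta_1$ is chosen at the end, so that $|\PP|\ge P^{1/2}$ for large $D$.
If $Z\ge P$, the claim follows from Lemma~\ref{lem:weight}(a) and the bound $\E|\KK|\ll Z^9$ of Lemma~\ref{lem:matrices}(b).
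Assume $Z<P$.
Proposition~\ref{prop:insert} and Lemma~\ref{lem:weight}(a),(b) give
\begin{equation}\label{eq:reduce}
\rho_u(\KK)=\sum_\psi S_\psi+O(Z^AD^\eps P^{-\delta}),
\end{equation}
where $S_\psi=\E_{a',a,b}\,\kappa_{\psi,a'}(a)\,\omega_{\psi,a'}(b)\,\E_{\ell\in\PP}\KK_\ell(a+b,a-b)$.

\emph{Step 2: Cauchy--Schwarz.}
For $n\in\Z$ and $\mu\in\OO'/\sqrt\Delta\,\OO'$, put
\[
C_{a',\ell}(n,\mu)=k\Big(\frac{\ell^2n}{mD}\Big)\sum_{b\in G}\omega_{\psi,a'}(b)\,\#\{\xi\in\fn_b:\xi\equiv\ell\mu,\ \Nr\xi=mD+\ell^2n\}.
\]
This vanishes unless $1\le n\le N_1:=Z^2D/P^2$. By \eqref{eq:kernel},
\[
S_\psi=|G|^{-2}\,\E_{a'}\sum_{a\in G}\sum_{\eta\in\fn_a}\kappa_{\psi,a'}(a)\,\E_{\ell\in\PP}|V_\ell|\,C_{a',\ell}(\Nr\eta,\eta).
\]
Group the pairs $(a,\eta)$ by the norm and the residue of $\eta$, and apply Cauchy--Schwarz.
Since $\sum_{n\le N_1}\mathsf r(n)^2\ll N_1D^\eps$ by \eqref{eq:r}, we obtain
\begin{equation}\label{eq:CS}
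S_\psi^2\ll\frac{N_1P^4D^\eps}{|G|^4}\,\E_{\ell,\ell'\in\PP}|I_{\ell,\ell'}|,\qquad
I_{\ell,\ell'}=\E_{a'}\sum_{n,\mu}C_{a',\ell}(n,\mu)\,C_{a',\ell'}(n,\mu).
\end{equation}
For the diagonal terms, note that $\gcd(mD+\ell^2n,D)=\gcd(n,D)$. Thus
\begin{equation}\label{eq:diag}
I_{\ell,\ell}\le\sum_{1\le n\le N_1}\mathsf r(mD+\ell^2n)^2\ll N_1D^\eps.
\end{equation}

\emph{Step 3: the off-diagonal terms.}
Let $\ell\ne\ell'$.
A pair $(\xi,\xi')\in\fn_b\times\fn_{b'}$ occurs in $I_{\ell,\ell'}$ for at most one $(n,\mu)$.
As $\ell$, $\ell'$, and $\Delta$ are pairwise coprime, such an $(n,\mu)$ exists exactly when
\[
\ell'\xi\equiv\ell\xi'\quad\text{and}\quad\Nr(\ell'\xi)-\Nr(\ell\xi')=m(\ell'^2-\ell^2)D.
\]
Apply Lemma~\ref{lem:comp} to the pair $(\ell'\xi,\ell\xi')$, with $s=b'+b$ and $t=b'-b$.
It shows that these $(\xi,\xi')$ correspond bijectively to the $x\in\Mat_2(\Z)$ with
\begin{equation}\label{eq:newx}
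\det x=m(\ell'^2-\ell^2),\qquad xM_s\equiv M_tx\bmod\ell,\qquad xM_s\equiv-M_tx\bmod\ell'.
\end{equation}
Hence $I_{\ell,\ell'}=|G|^2\,\E_{s,t}H_\psi(s,t)J(s,t)$, where
\[
J(s,t)=\sum_{x\text{ as in }\eqref{eq:newx}}k\Big(\frac{|\alpha|^2}{m\ell'^2}-1\Big)\,k\Big(\frac{|\beta|^2}{m\ell^2}-1\Big).
\]
The matrices that contribute are non-singular and have $\|x\|\ll ZP$.

Let $Y\ge1$.
By Lemma~\ref{lem:matrices}(b) with $q=1$, the pairs with $\max(y_s,y_t)>Y$ contribute $O((ZP)^9D^\eps Y^{-1/2})$ to $\E(H_\psi J)$.
For the other pairs, fix one of the $O((ZP)^6Y)$ possible matrices $x$ and one of the $O(P^8)$ pairs of residues of $M_s,M_t$ modulo $\ell\ell'$.
Fixing the residues restricts $s$ and $t$ separately, so it does not increase the cut norm of $H_\psi$.
By Lemma~\ref{lem:sep} and Lemma~\ref{lem:weight}(c), each such piece is $O((ZPY)^AD^{\eps-\delta_0/5})$.
Taking $Y$ to be a small power of $D$, we get
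\begin{equation}\label{eq:offdiag}
I_{\ell,\ell'}\ll|G|^2(ZP)^AD^{-\delta},
\end{equation}
where $A$ and $\delta$ do not depend on $\delta_2$.

Insert \eqref{eq:diag} and \eqref{eq:offdiag} into \eqref{eq:CS}, and use $|G|\gg D^{1/2-\eps}$. This gives
\[
S_\psi^2\ll Z^AD^\eps\big(P^{-1/2}+P^AD^{-\delta}\big).
\]
For sufficiently small $\delta_2$, the proposition now follows from \eqref{eq:reduce}.
\end{proof}

\subsection{Isolating one automorphic form}
Let $\varphi_j$, $j\ge1$, be a basis of real Hecke--Maass cusp forms on $X$, orthonormal for the hyperbolic area.
Let $r_j\in\R$ be their spectral parameters and $\lambda_j(m)$ their normalized Hecke eigenvalues.
For $r\in\R$, let $E_r$ be a real-valued multiple of the Eisenstein series $E(\cdot,\frac12+ir)$ by a scalar of modulus $1$.
Its Hecke eigenvalues are $\tau_r(m)=\sum_{m_1m_2=m}(m_1/m_2)^{ir}$.
Let $\varphi_0$ be the normalized constant, with $r_0=i/2$ and $\lambda_0=\tau_{i/2}$.
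We call all of these functions \emph{eigenforms}, and write $T=1+|r|$ for an eigenform with parameter $r$.
They are $O(T^Ay^{1/2})$ on $\FF$.

\begin{prop}\label{prop:isolate}
If $|u|\le1$, then $\rho_u(\varphi\otimes\varphi)\ll T^AD^{-\delta}$ for every eigenform $\varphi$.
\end{prop}

\begin{proof}
Put $\varrho_j=\rho_u(\varphi_j\otimes\varphi_j)$ and $\varrho(r)=\rho_u(E_r\otimes E_r)$.
These are $O(T^AD^\eps)$ by \eqref{eq:height} and Lemma~\ref{lem:weight}(a).
For the constant, Lemma~\ref{lem:weight}(b),(c) and Cauchy--Schwarz give $\varrho_0\ll\sum_\psi(\E H_\psi)^{1/2}\ll D^{-\delta}$.

If $\det x=m$, then $|\beta|^2/m=\sinh^2(\frac12\operatorname{dist}(z,x^{\mathsf t}z'))$.
So $\KK$ is obtained by applying the $m$-th Hecke operator to the automorphic kernel of the point-pair invariant $k$.
Let $h$ be even and holomorphic on a strip $|\operatorname{Im}r|\le A_0$, with $\|h\|:=\sup(1+|r|)^{A_0}|h(r)|$ finite, and let $k$ be its inverse Selberg transform.
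The inversion formulas \cite[\S1.8]{Iw} show that $|k(v)|+|k'(v)|\ll\|h\|(1+v)^{-A_1}$ for any given $A_1$, provided that $A_0$ is large.
We split $k$ dyadically and into real and imaginary parts, and apply Proposition~\ref{prop:disp} to each piece.
For a large absolute $A_0$, the spectral expansion of the kernel \cite[Thm.~7.4]{Iw} then yields
\begin{equation}\label{eq:spectral}
\sum_{j\ge0}h(r_j)\lambda_j(m)\varrho_j+\frac1{4\pi}\int_\R h(r)\tau_r(m)\varrho(r)\,dr\ll m^A\|h\|D^{-\delta}.
\end{equation}

\emph{Cusp forms.}
Fix $n\ge1$, put $T=1+|r_n|$, and take $h(r)=e^{-(r-r_n)^2}+e^{-(r+r_n)^2}$.
If $\varphi$ is an eigenform with eigenvalues $\lambda(m)$, then
\[
\sum_m\lambda_n(m)\lambda(m)m^{-w}=L(w,\varphi_n\times\varphi)/\zeta(2w).
\]
For $\lambda=\tau_r$, the numerator is $L(w+ir,\varphi_n)L(w-ir,\varphi_n)$.
By Rankin--Selberg theory and multiplicity one, this function is holomorphic on $\operatorname{Re}w\ge\frac34$, except for a simple pole at $w=1$ when $\varphi=\varphi_n$.
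The residue there is $L(1,\mathrm{sym}^2\varphi_n)/\zeta(2)\gg T^{-1}$ \cite{HL}.
Away from the pole, the function is polynomially bounded in $w$ and both spectral parameters, by convexity \cite[Ch.~5]{IK}.
For $W\ge1$, multiply \eqref{eq:spectral} by $W^{-1}\lambda_n(m)e^{-m/W}$ and sum over $m$.
Mellin inversion and a shift to $\operatorname{Re}w=\frac34$ give
\[
\varrho_n\ll T^A\big(D^\eps W^{-1/4}+W^AD^{-\delta}\big).
\]
This proves the claim for cusp forms.

\emph{Eisenstein series.}
After enlarging $A_0$, we may now remove the discrete terms from \eqref{eq:spectral} with $m=1$. Thus
\begin{equation}\label{eq:continuous}
\int_\R h(r)\varrho(r)\,dr\ll\|h\|D^{-\delta}.
\end{equation}
Fix $r_*\in\R$ and put $T=1+|r_*|$. Define
\[
\Theta(r)=r^2\zeta(1+2ir)\zeta(1-2ir)e^{-(r-r_*)^2},
\]
which is entire.
We have $E_r\otimes E_r=E(\cdot,\frac12+ir)\otimes E(\cdot,\frac12-ir)$.
For $|\operatorname{Re}w-\frac12|\le\frac18$, the function $\zeta(2w)E(z,w)$ is holomorphic in $w$ and is $O((1+|w|)^Ay)$ on $\FF$.
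By \eqref{eq:height}, $\Theta\varrho$ therefore extends holomorphically to $|\operatorname{Im}r|\le\frac18$, with integrals $O(T^AD^\eps)$ of its modulus along horizontal lines.

Since $\varrho$ is even, we may apply \eqref{eq:continuous} to $h(r)=\Theta(r)e^{ivr}+\Theta(-r)e^{-ivr}$, for $v\in\R$.
Combining the result with a shift of contour, we find
\[
\int_\R\Theta(r)\varrho(r)e^{ivr}\,dr\ll T^A\min\big(e^{A|v|}D^{-\delta},\,D^\eps e^{-|v|/8}\big).
\]
Fourier inversion gives $\Theta(r_*)\varrho(r_*)\ll T^AD^{-\delta}$.
Finally, $\Theta(r_*)=|r_*\zeta(1+2ir_*)|^2\gg1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:star}}
For $u,v\colon G\to\R$, put
\[
Q_{c,d}(u,v)=\E_s\,u(s)v(s+2d)F(s+c)F(s+c+2d),\qquad Q(u,v)=\E_{c,d}\,Q_{c,d}(u,v)^2.
\]
The linear functional $\mathcal D(u)=\E_{c,d}\,Q_{c,d}(u,F)\,Q_{c,d}(F,F)$ satisfies $\mathcal D(F)=\|F\|_*^8$.

\begin{lem}\label{lem:dual}
For every eigenform $\varphi$, we have $\mathcal D(\varphi)\ll T^AD^{-\delta}$.
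\end{lem}

\begin{proof}
Let $u$ be any real function on $G$. Cauchy--Schwarz gives $\mathcal D(u)^2\le Q(u,F)$.
Put $u_{c,e}(s)=u(s)u(s+e)F(s+c)F(s+c+e)$.
Expanding the square shows that $Q(u,v)=\E_{c,e}\langle u_{c,e},v_{c,e}\rangle$, in the notation of \eqref{eq:psd}.
Hence $Q(u,F)^2\le Q(u,u)Q(F,F)\le Q(u,u)$.
Next put $p_{c,d}(s)=u(s)u(s+2d)F(s+c)F(s+c+2d)$. Then
\[
\rho_u(u\otimes u)=\E_{a,b,c,d}\,p_{c,d}(a+b)\,p_{c,d}(a-b-2d)=\E_{c,d}\langle p_{c,d},p_{c,d}\rangle\ge Q(u,u).
\]
Altogether, $\mathcal D(\varphi)^4\le\rho_\varphi(\varphi\otimes\varphi)$.

Now take $u=\varphi\cdot\one[y_s\le Y]$, so that $u\ll T^AY^{1/2}$.
Proposition~\ref{prop:isolate} gives $\rho_u(\varphi\otimes\varphi)\ll T^AYD^{-\delta}$.
The quadruple $(a+b,a-b,a+b+2d,a-b-2d)$ is uniformly distributed on a subgroup of index $[G:2G]^2$ in $\{s_1+s_2=s_3+s_4\}$.
By Cauchy--Schwarz in $s_1$ and by \eqref{eq:height},
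\[
\rho_\varphi(\varphi\otimes\varphi)-\rho_u(\varphi\otimes\varphi)\ll D^\eps\,\E|\varphi-u|\cdot\E|\varphi|\cdot\E\varphi^2\ll T^AD^\eps Y^{-1/2}.
\]
Take $Y$ to be a small power of $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:star}]
For real $f_0\in C_c^\infty(X)$, put $\mathcal S(f_0)=\|f_0\|_\infty+\|(1+\Omega)^Nf_0\|_2$, with $N$ a large absolute constant.
Suppose that $\mathcal S(f_0)$ equals a sufficiently small absolute constant.
Then $F=f_0-\int f_0$ is bounded by $1$, and it satisfies \eqref{eq:F} by Proposition~\ref{prop:duke}.
The functional $\mathcal D$ is a finite combination of point evaluations, so we may apply it termwise to the spectral expansion of $F$.
Lemma~\ref{lem:dual}, Parseval, and Weyl's law give $\|F\|_*^8=\mathcal D(F)\ll D^{-\delta}$.
By homogeneity, $\|f_0-\int f_0\|_*\ll\mathcal S(f_0)D^{-\delta}$ for all such $f_0$.

Now let $\|f\|_\Lip\le1$ and $0<\nu\le\frac12$.
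Smooth $f$ at scale $\nu$ and cut it off above height $1/\nu$.
This gives $f_0$ with $|f_0|\le1$, $\mathcal S(f_0)\ll\nu^{-A}$, and $|f-f_0|\ll\nu+\one[y>1/\nu]$.
Exchange the eight factors one at a time and use \eqref{eq:height}.
We obtain $\|f-\int f\|_*^8\ll\nu D^\eps+\nu^{-A}D^{-\delta}$, which proves the theorem.
\end{proof}

\section{Planes in Euclidean four-space}\label{s:planes}
In this section $D$ is again an admissible discriminant, and $K=\Q(\sqrt{-D})$.
Let $\mathbf B$ be the rational Hamilton quaternions, with the orders $\mathcal L=\Z^4$ and $\mathcal H$ of Lipschitz and Hurwitz.

\subsection{Setup: Klein vectors and contents}
We use the following facts from \cite[\S2]{AEW}.
The map $L\mapsto(a_1,a_2)$ is a bijection from $\RR_D$ onto the primitive elements with $|a_1|^2=|a_2|^2=D$ of the lattice $\{(a_1,a_2)\in\Z^3\times\Z^3:a_1\equiv a_2\bmod2\}$.
The lattice $L^\perp$ also has discriminant $D$, and
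\begin{equation}\label{eq:klein}
L\otimes\Q=\{x\in\mathbf B:a_1x=xa_2\},\qquad L^\perp\otimes\Q=\{x\in\mathbf B:a_1x=-xa_2\}.
\end{equation}
Over $\R$, the normalized Klein vectors identify the oriented Grassmannian equivariantly with $S^2\times S^2$.

Let $m_i$ be the greatest common divisor of the coordinates of $a_i$.
Call $L$ \emph{good} if $m_1,m_2\le D^{1/10}$.

\begin{lem}\label{lem:good}
All but a proportion $O(D^{\eps-1/10})$ of the planes in $\RR_D$ are good.
For good $L$, the primitive binary forms attached to $L$ and $L^\perp$ have discriminants of absolute value at least $D^{3/5}/4$.
\end{lem}

\begin{proof}
By Gauss and Siegel, $\Z^3$ has $O(n^{1/2+\eps})$ vectors of norm $n$, and $\gg n^{1/2-\eps}$ primitive ones if $n\not\equiv0,4,7\pmod 8$.
If $4\nmid D$, every pair of primitive vectors of norm $D$ that are congruent modulo $2$ gives a plane.
If $4\mid D$, then $D/4\equiv1,2\pmod4$, and we may double any pair of primitive vectors of norm $D/4$ that are incongruent modulo $2$.
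In this case a cyclic permutation of coordinates changes the class modulo $2$.
In both cases $|\RR_D|\gg D^{1-\eps}$.
Summing over $m_i>D^{1/10}$ with $m_i^2\mid D$, we see that $O(D^{9/10+\eps})$ planes are not good.

Let $g$ be the greatest common divisor of the entries of a Gram matrix of $L$, so that $g^2\mid D$.
Let $\mathrm{pr}$ be the orthogonal projection onto $L\otimes\Q$.
It maps $\mathcal L$ into the dual lattice of $L$, which lies in $(g/D)L$.
By \eqref{eq:klein}, $a_1xa_2=Dx-2D\,\mathrm{pr}(x)$. Hence $a_1\mathcal La_2\subset g\mathcal L$.
For odd $p$, the ring $\mathcal L/p\mathcal L\cong\Mat_2(\mathbb F_p)$ is simple, so $(a_1/m_1)\mathcal L(a_2/m_2)\not\subset p\mathcal L$.
As $16\nmid D$, it follows that $g\mid2m_1m_2$.
The form on $L$ has discriminant $-4D$ and content at most $2g\le4D^{1/5}$.
The same argument applies to $L^\perp$.
\end{proof}

\subsection{The class group action}
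We recall the action used in \cite{AEW}, in a form that treats all $D$ at once.
Put $U=(1+2\mathcal H_2)\times\prod_{p\ne2}\mathcal H_p^\times$, a subgroup of $\widehat{\mathcal L}^\times$.
The order $\mathcal H$ has class number one, and $\mathcal H^\times/\{\pm1\}\cong(\mathcal H/2\mathcal H)^\times$.
Hence $\mathbf B^\times(\A_f)=\mathbf B^\times U$ and $\mathbf B^\times\cap U=\{\pm1\}$.

A vector $a\in\Z^3$ of norm $D$ defines an embedding $\iota_a\colon K\to\mathbf B$ with $\sqrt{-D}\mapsto a$.
For a finite idele $\sigma$ of $K$, write $\iota_a(\sigma)=\gamma u$ with $\gamma\in\mathbf B^\times$ and $u\in U$, and put
\[
\sigma\cdot a=\gamma^{-1}a\gamma=uau^{-1}\in\Z^3.
\]
This is a continuous action of the compact group $\mathcal C=K^\times\backslash\A_{K,f}^\times$.

For $L\in\RR_D$, write $\iota_{a_1}(\sigma)=\gamma_1u_1$ and $\iota_{a_2}(\tau)=\gamma_2u_2$. Put
\[
(\sigma,\tau)\cdot L=\gamma_1^{-1}(L\otimes\Q)\gamma_2\cap\mathcal L,
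\]
with the transported orientation.
By \eqref{eq:klein}, its completion is $u_1\widehat Lu_2^{-1}$, so its discriminant is $D$.
Its Klein vectors are then $\sigma\cdot a_1$ and $\tau\cdot a_2$.
Thus $\mathcal C\times\mathcal C$ acts on $\RR_D$.

Both spaces in \eqref{eq:klein} are $K$-lines under left multiplication through $\iota_{a_1}$.
Right multiplication by $\iota_{a_2}(\tau)$ acts as $\tau$ on the first and as $\bar\tau$ on the second.
The completion of $\gamma_1\mathcal L\gamma_2^{-1}$ is $\iota_{a_1}(\sigma)\widehat{\mathcal L}\,\iota_{a_2}(\tau)^{-1}$, and $\tau\bar\tau\in\Q^\times\widehat\Z^\times$.
Intersecting with the two lines, we get
\begin{equation}\label{eq:shapes}
[(\sigma,\tau)\cdot L]=[\sigma\tau^{-1}L],\qquad[((\sigma,\tau)\cdot L)^\perp]=[\sigma\tau L^\perp],
\end{equation}
where ideles act on lattices in a $K$-line as usual.
In the same way, $[(\sigma\cdot a)^\perp]=[\sigma^2(a^\perp\cap\Z^3)]$.
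Recall that a lattice $\Lambda$ in a $K$-line is an invertible module over its multiplier ring $\OO_\Lambda$.
The discriminant of $\OO_\Lambda$ is that of the primitive form attached to $\Lambda$, and $\mathcal C$ acts on the class of $\Lambda$ through a surjection onto $\Pic(\OO_\Lambda)$.

\begin{lem}\label{lem:marginal}
Let $a$ be a Klein vector of a good plane, and let $\sigma$ be uniform in $\mathcal C$.
Then $\sigma\cdot a/\sqrt D\in S^2$ and $[(\sigma\cdot a)^\perp]\in\XX$ each equidistribute, with error $O(\|f\|_\Lip D^{-\delta})$ for a test function $f$.
\end{lem}

\begin{proof}
Let $n\ge D^{4/5}$ be the norm of the primitive part of $a$.
By smoothing, it suffices to prove the estimates with Sobolev norms.
The first claim is Duke's theorem on the sphere \cite{Du,DSP}.
For the present formulation, note that $S^2$ is the adelic quotient of $\mathbf B^\times/\Q^\times$ by $U$ and a circle, and repeat the cuspidal case of Proposition~\ref{prop:duke} with $q=1$ and $\chi=1$.
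The relevant order is $\iota_a^{-1}(\mathcal H)$, which has discriminant $-n$ or $-4n$ and odd conductor.
At $2$ and $\infty$ the group is compact and the local integrals are bounded.
Spherical harmonics of degree $j\ge1$ transfer to cuspidal representations of $\GL_2$ of analytic conductor $O(j^A)$.

The lattice $a^\perp\cap\Z^3$ has cyclic discriminant group of order $n$.
So its Gram matrix is primitive, and its multiplier ring $\OO$ has discriminant $-n$ or $-4n$.
Its class moves uniformly over a coset of $2\Pic(\OO)$.
Detect this coset by quadratic characters and apply Proposition~\ref{prop:duke}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:triple} and~\ref{thm:indep}}
\begin{proof}[Proof of Theorem~\ref{thm:indep}]
By Lemma~\ref{lem:good}, it suffices to bound the average over the $\mathcal C\times\mathcal C$-orbit of a good plane $L$.
Write $\mathcal C$ additively, and split
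\[
f_1\otimes f_2-\textstyle\int f_1\int f_2=(f_1-\int f_1)\otimes f_2+(\int f_1)\otimes(f_2-\int f_2).
\]
By \eqref{eq:shapes}, the first term contributes an average of the form
\[
\E_{\sigma,\tau\in\mathcal C}\,w_1(\sigma)\,w_2(\tau)\,w_3(\sigma+\tau)\,F_1(\sigma-\tau),\qquad|w_i|\le1.
\]
Here $F_1$ is the pullback to $\mathcal C$ of a translate of the function $f_1-\int f_1$ on $\Pic(\OO_L)$.
Replace $(\sigma,\tau)$ by $(\sigma+c+d,\tau-e-d)$ and average over $c,d,e\in\mathcal C$.
The arguments of $w_1$, $w_2$, and $w_3$ do not involve $e$, $c$, and $d$, respectively, while that of $F_1$ is shifted by $c+e+2d$.
Three applications of Cauchy--Schwarz remove the $w_i$ and bound the average by $\|F_1\|_*$.
This quantity is unchanged by translations and by pullback along surjections.
It is therefore $O(D^{-\delta})$, by Theorem~\ref{thm:star} and Lemma~\ref{lem:good}.
For the second term, replace $\tau$ by $-\tau$ and use $\Pic(\OO_{L^\perp})$.
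\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triple} and Corollary~\ref{cor:four}]
Let $g_i(a)$ be a Lipschitz function of $a/\sqrt D$ for the theorem, and of $[a^\perp]$ for the corollary.
On each orbit the two Klein vectors are independent.
By Lemmas~\ref{lem:good} and~\ref{lem:marginal}, the average of $g_1(a_1)g_2(a_2)$ over $\RR_D$ is $\int g_1\int g_2+O(\|g_1\|_\Lip\|g_2\|_\Lip D^{-\delta})$.
Theorem~\ref{thm:indep} now gives the required estimate for products of four Lipschitz functions on $S^2\times S^2\times\XX^2$ and on $\XX^4$.

Let $\|\Phi\|_\Lip\le1$ and $0<\nu\le\frac12$.
By the product case, the proportion of planes for which one of the shapes has height above $1/\nu$ is $O(\nu+D^{-\delta})$.
Using partitions of unity at scale $\nu$, we can write $\Phi$ as a sum of $O(\nu^{-A})$ products of functions of Lipschitz norm $O(\nu^{-A})$, plus a bounded remainder that is $O(\nu)$ where all heights are at most $1/\nu$.
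The total error is $O(\nu+\nu^{-A}D^{-\delta})$.
Take $\nu$ to be a small negative power of $D$.
\end{proof}

\section{Open Problems}\label{s:open}
By Theorem~\ref{thm:indep}, a solution of the next problem would give the full conjecture of \cite{AEW} with a polynomial rate.

\begin{problem}
In the setting of Lemma~\ref{lem:marginal}, prove that the pairs $(\sigma\cdot a/\sqrt D,[(\sigma\cdot a)^\perp])$ equidistribute in $S^2\times\XX$ with a polynomial rate.
\end{problem}

For a quaternary form of non-square discriminant, $L$ and $L^\perp$ belong to different quadratic fields, and the pattern $(s,t,s-t,s+t)$ is no longer available.

\begin{problem}
Prove the analogue of Theorem~\ref{thm:triple} for positive definite quaternary forms of non-square discriminant.
\end{problem}

Our argument is tied to the parallelogram law and does not see cubic phases.

\begin{problem}
Prove Theorem~\ref{thm:U3} for the $U^k$-norms with $k\ge4$, without using small split primes.
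\end{problem}

\begin{thebibliography}{AFMW}
\bibitem[AAW]{AAW} M.~Aka, K.~Andritsch, and A.~Wieser, \emph{Planes in quadratic 4-space and associated shapes of lattices}, arXiv:2606.03472.
\bibitem[AES]{AES} M.~Aka, M.~Einsiedler, and U.~Shapira, \emph{Integer points on spheres and their orthogonal lattices}, Invent. Math. \textbf{206} (2016), 379--396.
\bibitem[AEW]{AEW} M.~Aka, M.~Einsiedler, and A.~Wieser, \emph{Planes in four-space and four associated CM points}, Duke Math. J. \textbf{171} (2022), 1469--1529.
\bibitem[AFMW]{AFMW} M.~Aka, P.~Feller, A.~B. Miller, and A.~Wieser, \emph{Seifert surfaces in the four-ball and composition of binary quadratic forms}, arXiv:2311.17746.
\bibitem[AMW]{AMW} M.~Aka, A.~Musso, and A.~Wieser, \emph{Equidistribution of rational subspaces and their shapes}, Ergodic Theory Dynam. Systems \textbf{44} (2024), 2009--2062.
\bibitem[BBR]{BBR} V.~Blomer, F.~Brumley, and M.~Radziwi\l\l, \emph{Joint Linnik problems}, arXiv:2603.05609.
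\bibitem[CU]{CU} L.~Clozel and E.~Ullmo, \emph{\'Equidistribution de mesures alg\'ebriques}, Compos. Math. \textbf{141} (2005).
\bibitem[Di]{Di} R.~Di, \emph{Effective joint equidistribution of subspaces of bounded height in rigid adelic spaces}, arXiv:2608.30608.
\bibitem[Du]{Du} W.~Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988).
\bibitem[DFI]{DFI} W.~Duke, J.~Friedlander, and H.~Iwaniec, \emph{Bilinear forms with Kloosterman fractions}, Invent. Math. \textbf{128} (1997).
\bibitem[DSP]{DSP} W.~Duke and R.~Schulze-Pillot, \emph{Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids}, Invent. Math. \textbf{99} (1990).
\bibitem[ELMV]{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel, and A.~Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. \textbf{173} (2011).
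\bibitem[Go]{Go} W.~T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001).
\bibitem[GT]{GT} B.~Green and T.~Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010).
\bibitem[GZ]{GZ} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986).
\bibitem[HM]{HM} G.~Harcos and Ph.~Michel, \emph{The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points.~II}, Invent. Math. \textbf{163} (2006).
\bibitem[HL]{HL} J.~Hoffstein and P.~Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. \textbf{140} (1994).
\bibitem[HK]{HK} T.~Horesh and Y.~Karasik, \emph{Equidistribution of primitive lattices in $\R^n$}, Q. J. Math. \textbf{74} (2023).
\bibitem[Iw]{Iw} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
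\bibitem[IK]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem[Li]{Li} Yu.~V. Linnik, \emph{The dispersion method in binary additive problems}, Amer. Math. Soc., 1963.
\bibitem[Ma]{Ma} H.~Maass, \emph{\"Uber die Verteilung der zweidimensionalen Untergitter in einem euklidischen Gitter}, Math. Ann. \textbf{137} (1959).
\bibitem[MV]{MV} Ph.~Michel and A.~Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES \textbf{111} (2010).
\bibitem[Op]{Op} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$}, preprint, 2026.
\bibitem[Sch]{Sch} W.~M. Schmidt, \emph{The distribution of sublattices of $\Z^m$}, Monatsh. Math. \textbf{125} (1998).
\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compos. Math. \textbf{54} (1985).
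\bibitem[YZZ]{YZZ} X.~Yuan, S.-W. Zhang, and W.~Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, Princeton Univ. Press, 2013.
\end{thebibliography}
\end{document}
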